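\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Topological rigidity of solvable Lie foliations]{Foliated homotopy equivalence and topological rigidity of solvable Lie foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the foliated analogue of the Borel conjecture for transversely parallelizable foliations with solvable structural Lie algebra. If the leaves are contractible and of dimension at least five, then every leafwise homotopy equivalence to such a foliation is leafwise homotopic to a foliated homeomorphism, and the same is true in families. When the leaves are dense, this applies to all foliated homotopy equivalences. It follows that the solvable Lie foliations with dense contractible leaves of dimension at least five are classified up to homeomorphism by dense polycyclic subgroups, and that the nilpotent ones are homeomorphic to homogeneous foliations.
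\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem about Riemannian foliations is to decide how much of a foliation is determined by its foliated homotopy type. A. El Kacimi and M. Nicolau \cite{EKN} showed that basic cohomology is a topological invariant. M. Benameur and A. Rey-Alcantara \cite{BenRA} proved the homotopy invariance of the basic signature of taut foliations. G. Habib and K. Richardson \cite{HR} removed the tautness assumption and showed that the dimension, the basic Lichnerowicz cohomology and the \'Alvarez class are also foliated homotopy invariants.

For manifolds, the homotopy invariance of the signature is the first in a chain of statements. The next is the Novikov conjecture, whose leafwise version was studied by P. Baum and A. Connes \cite{BC}. The last is the Borel conjecture, which says that a homotopy equivalence between closed aspherical manifolds is homotopic to a homeomorphism. Its foliated analogue asks whether a leafwise homotopy equivalence between foliations with contractible leaves can be deformed along the leaves to a foliated homeomorphism. In this paper we answer this question affirmatively for transversely parallelizable foliations with solvable structural Lie algebra and leaves of dimension at least five.

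The question is also part of the classification problem for Riemannian foliations. P. Molino's theory \cite{Mo} reduces their structure to that of Lie foliations with dense leaves. A. Haefliger \cite{Hae} observed that a Lie foliation with contractible leaves is a classifying space, from which all Lie foliations with the same holonomy group are pulled back. It is therefore unique up to leafwise homotopy equivalence, and one would like to know whether it is unique as a foliation.

Several results have identified such foliations in special cases. Lie flows with dense orbits are linear flows on tori, by P. Caron and Y. Carri\`ere \cite{CC}. Lie foliations of closed $4$-manifolds modelled on the affine group of the line were classified by S. Matsumoto and N. Tsuchiya \cite{MT}. Nonsingular closed one-forms on tori of high dimension were studied by J.-C. Sikorav \cite{Si}. G. Meigniez and H. Nozawa \cite{MN} proved a rigidity theorem under the assumption that the leaves are locally symmetric of noncompact type. In arbitrary dimension and codimension, Haefliger showed that nilpotent Lie foliations are inverse images of homogeneous ones, and Meigniez \cite{Me1} showed that this fails for solvable groups. The Borel conjecture for the underlying manifolds is known in the cases that concern us (see \cite{Wa}, \cite{FH}), but the homeomorphisms it provides need not respect the leaves. We know of no earlier theorem that produces foliated homeomorphisms in arbitrary codimension and large leaf dimension without a hypothesis on the metric of the leaves.

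Here is an outline of the paper. Section \ref{prelim} recalls the facts about Lie foliations that we need, together with two theorems of geometric topology, due to Chapman--Ferry and to Edwards--Kirby. In Section \ref{towers} we attach to each dense polycyclic subgroup of a solvable group a model foliation, which is an iterated bundle of tori with linear foliations.

The main step is Proposition \ref{extension} in Section \ref{extsection}. A leafwise homotopy equivalence has bounded tracks, so it looks almost like a homeomorphism in a sufficiently long foliation chart. We cover each torus of the model by long thin charts, which fall into a bounded number of disjoint families, and we glue local homeomorphisms one family at a time. The leaves may have exponential growth, so no single scale works for all the tori. We choose the scale on each torus only after the construction in progress on its base has been fixed. Long thin covers were introduced in controlled topology by F. T. Farrell and L. E. Jones \cite{FJ}; see also \cite{BLR}. The successive choice of scales is modelled on the decomposition complexity of \cite{GTY}, and the use of the Chapman--Ferry theorem after a rescaling is in the spirit of \cite{FW}. The proof does not use the Borel conjecture for the ambient manifolds.

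In Theorem \ref{main} we prove the rigidity statement, also in families. In particular the homeomorphism is unique up to leafwise isotopy, which has no counterpart for aspherical manifolds. In Corollary \ref{minimalcor} we show that, when the leaves are dense, the theorem applies to every foliated homotopy equivalence in the sense of \cite{HR}, with no assumption on the second foliation. Theorem \ref{classification} then classifies solvable Lie foliations with dense contractible leaves of dimension at least five, and Corollary \ref{homogeneous} improves Haefliger's inverse image to a homeomorphism. The homeomorphisms cannot in general be made smooth (Remark \ref{sharp}). We do not treat nonsolvable structural algebras or leaves of dimension less than five. For a Riemannian foliation that is not transversely parallelizable, our theorem applies to the lift to the transverse frame bundle.

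\section{Preliminaries}\label{prelim}

\subsection{Riemannian and Lie foliations}

Closed manifolds are connected. Foliations are smooth unless we say otherwise, but maps are only assumed to be continuous. The facts in this subsection can be found in \cite[Chapters 4 and 5]{Mo} and \cite[Chapter 4]{MM}.

Let $G$ be a simply connected Lie group. A \textbf{Lie $G$-foliation} of a closed manifold $M$ is given by a homomorphism $\pi_1M\to G$ and an equivariant submersion $D:\widetilde M\to G$ of the universal cover, where $G$ acts on itself on the left. The image $\Gamma$ of $\pi_1M$ is the \textbf{holonomy group}. By Fedida's theorem, $D$ is a fiber bundle whose fibers are the leaves of the lifted foliation. The leaves in $M$ are dense if and only if $\Gamma$ is dense in $G$. If the leaves are contractible, then $\pi_1M\to\Gamma$ is an isomorphism and the fibers of $D$ are contractible.

A foliation is \textbf{transversely parallelizable} if its normal bundle has a global frame that is invariant under holonomy. Such foliations are Riemannian. Lie foliations are examples, and so is the lift of any Riemannian foliation to its transverse orthonormal frame bundle.

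\begin{theorem}[Molino]\label{molino}
Let $\F$ be a transversely parallelizable foliation of a closed manifold $M$. The leaf closures are the fibers of a bundle $M\to W$ over a closed manifold. Over a small ball $Z\subset W$, the foliation is isomorphic to $Z\times(N,\F_N)$, where $Z$ is foliated by points and $\F_N$ is a Lie foliation with dense leaves of a closed manifold $N$.
\end{theorem}

The Lie algebra of the group of $\F_N$ is the \textbf{structural Lie algebra} of $\F$. For a Lie $G$-foliation, it is the Lie algebra of the closure of $\Gamma$.

\subsection{Foliated and leafwise homotopies}

A map between foliated manifolds is \textbf{foliated} if it sends each leaf into a leaf. It then induces maps between local transversals.

\begin{definition}
A homotopy $H_t$ through foliated maps is called a \textbf{foliated homotopy}. It is \textbf{leafwise} if, in addition, each track $t\mapsto H_t(y)$ lies in a single leaf. Foliated and leafwise homotopy equivalences are defined accordingly. A \textbf{foliated homeomorphism} is a homeomorphism that maps leaves onto leaves.
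\end{definition}

Foliated homotopy equivalence is the relation used in \cite{HR}, except that we do not require smoothness.

\begin{lemma}\label{transverse}
A leafwise homotopy equivalence $f:M'\to M$ between closed foliated manifolds induces local homeomorphisms of transversals, and it restricts to homotopy equivalences between corresponding leaves. The two foliations have the same dimension and codimension.
\end{lemma}

\begin{proof}
Let $g$ be a leafwise homotopy inverse. On transversals, the germs of $gf$ and $fg$ are holonomy transformations along tracks. Thus $f$ and $g$ are locally injective on transversals. By invariance of domain, the codimensions agree and $f$ is a local homeomorphism on transversals. The homotopies restrict to the leaves, and $\dim M'=\dim M$ because closed homotopy equivalent manifolds have the same dimension.
\end{proof}

\begin{lemma}[See \cite{Hae}]\label{classifying}
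Let $M$ and $M'$ carry Lie $G$-foliations with contractible leaves and the same holonomy group $\Gamma$. There is a $\Gamma$-equivariant map $\widetilde M'\to\widetilde M$ over $G$, and any two such maps induce leafwise homotopic maps $M'\to M$. These maps are leafwise homotopy equivalences.
\end{lemma}

\begin{proof}
Such maps are the sections of the bundle $(\widetilde M'\times_G\widetilde M)/\Gamma\to M'$, which has contractible fibers. For the last assertion, exchange $M$ and $M'$ and apply the uniqueness to both composites.
\end{proof}

\subsection{Known results on approximation by homeomorphisms}

We give $\R^p$ the maximum norm and write
\[
Q=(-1,1)^p,\qquad Q_\eta=[-1+\eta,1-\eta]^p .
\]
The closed $\eta$-neighborhood of a set $K\subset\R^p$ is denoted by $K^{+\eta}$.

Let $X$ be a topological $p$-manifold without boundary. A proper map $f:X\to Q$ is a \textbf{$\delta$-equivalence over} $K\subset Q$ if there are a map $g:K\to X$ and two homotopies as follows. The first joins $fg$ to the inclusion of $K$ and has tracks of diameter less than $\delta$. The second joins $gf$ to the inclusion of $f^{-1}(K)$, and the images of its tracks under $f$ have diameter less than $\delta$.

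\begin{theorem}[Chapman--Ferry \cite{CF}]\label{CFthm}
Let $p\geq5$, let $K\subset\operatorname{int}K'$ be compact cubes in $Q$, and let $\varepsilon>0$. There is $\delta>0$ with the following property. If a proper map $f:X\to Q$ from a $p$-manifold is a $\delta$-equivalence over $K'$, then there is a proper map $f':X\to Q$ with $|f'-f|<\varepsilon$ that restricts to a homeomorphism $f'^{-1}(K)\to K$.
\end{theorem}

This is the local form of the $\alpha$-approximation theorem. It is obtained, as in \cite[Section 5]{CF}, by applying the handle theorem of \cite[Section 4]{CF} successively to the small handles of a neighborhood of $K$.

\begin{theorem}[Edwards--Kirby {\cite[Theorem 5.1]{EdK}}]\label{EKthm}
Let $K\subset\operatorname{int}K'$ and $L\subset\operatorname{int}L'$ be compact subsets of $\R^p$ with $L'\subset K'$, and let $\varepsilon>0$. There is $\delta>0$ such that the following objects can be assigned, continuously in $u$, to each embedding $u:K'\to\R^p$ with $|u-\id|<\delta$.
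\begin{enumerate}
\item[(a)] A homeomorphism $\Psi$ of $\R^p$ with $|\Psi-\id|<\varepsilon$ and $\Psi=u$ on $K$.
\item[(b)] An isotopy of embeddings $u_s:K'\to\R^p$ with $|u_s-\id|<\varepsilon$, $u_0=u$, and $u_1=\id$ on $K$. If $u=\id$ on $L'$, then $u_s=\id$ on $L$ for all $s$.
\end{enumerate}
\end{theorem}

The isotopy in (b) is stationary outside a compact subset of $\operatorname{int}K'$, and one gets (a) by extending $u\circ u_1^{-1}$ by the identity. We also need an elementary fact.

\begin{lemma}\label{injective}
Let $u:K^{+\rho}\to\R^p$ be continuous and locally injective, with $|u-\id|<\delta<\rho/4$. Then $u$ is injective on $K$.
\end{lemma}

\begin{proof}
Fix $x\in K$. Let $B$ be the closed ball of radius $\rho$ about $x$, and let $U$ be the open ball of radius $\rho-\delta$. No point of $\partial B$ is mapped into $U$. Hence $B\cap u^{-1}(U)\to U$ is a proper local homeomorphism, and so a trivial covering. Each sheet is the image of a map $U\to B$ that moves points by less than $\delta$, so it contains $x$ by Brouwer's theorem. There is therefore only one sheet. If $u(y)=u(x)$, then $|y-x|<2\delta$, so $y$ lies in this sheet and $y=x$.
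\end{proof}

\section{Topological rigidity and classification}

\subsection{Linear towers and model foliations}\label{towers}

In the next definition the foliations may be merely topological. We write $T^m=\R^m/\Z^m$.

\begin{definition}
A \textbf{box} in a foliated manifold with $j$-dimensional leaves is an open set identified with $Z\times Q$, where $Z$ is homeomorphic to a Euclidean space, $Q=(-1,1)^j$, and each slice $\{z\}\times Q$ is an open subset of a leaf.

A \textbf{linear tower} is a sequence of maps of foliated manifolds
\[
M_r\to M_{r-1}\to\dots\to M_0,
\]
with $M_0$ foliated by points, such that the following holds for each $i<r$. There are an integer $m$ and a subspace $V\subset\R^m$ with $V\cap\Z^m=0$ such that, over any box $B=Z\times Q$ of $M_i$, the manifold $M_{i+1}$ is homeomorphic over $B$ to $B\times T^m$, with the sets $\{z\}\times Q\times(t+V)$ corresponding to open subsets of leaves.

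A closed foliated manifold $M$ is \textbf{locally a linear tower} if it has a map to a closed manifold $W$ such that each point of $W$ has a Euclidean neighborhood $Z$ over which $M$ is the top of a linear tower with $M_0=Z$.
\end{definition}

The leaves of a linear tower are contractible, being iterated bundles of Euclidean spaces. The fact that dense polycyclic groups are holonomy groups is due to Haefliger \cite{Hae} in the nilpotent case and to Meigniez \cite{Me2} in general. We give a construction because we need its local form.

\begin{proposition}\label{model}
Let $\Gamma$ be a dense polycyclic subgroup of a simply connected solvable Lie group $G$. There is a closed manifold $Y(G,\Gamma)$ with a Lie $G$-foliation that has contractible leaves and holonomy group $\Gamma$. The dimension of $Y(G,\Gamma)$ is the Hirsch length of $\Gamma$. For any manifold $W$ foliated by points, $W\times Y(G,\Gamma)$ is the top of a linear tower with base $W$.
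\end{proposition}

\begin{proof}
Let $G=G_0\supset\dots\supset G_r=1$ be the derived series. Its terms are closed, and the successive quotients are vector groups. Put $\Gamma_i=\Gamma\cap G_i$. This group contains the $i$th derived group of $\Gamma$, so it is dense in $G_i$.

Let $Y_0$ be a point. Suppose that we have a closed manifold $Y_i$, a covering $\widetilde Y_i$ with group $\Gamma/\Gamma_i$, and an equivariant bundle $D_i:\widetilde Y_i\to G/G_i$ with contractible fibers. Set
\[
\overline G=G/G_{i+1},\qquad\overline\Gamma=\Gamma/\Gamma_{i+1},\qquad \Lambda=\Gamma_i/\Gamma_{i+1},\qquad E=\Lambda\otimes\R .
\]
Since $\Gamma$ is polycyclic, $\Lambda\cong\Z^m$ for some $m$. The inclusion of $\Lambda$ extends to a surjective linear map $\alpha:E\to G_i/G_{i+1}$, and the kernel $V$ of $\alpha$ satisfies $V\cap\Lambda=0$.

Let $\mathbf E$ be the quotient of $E\rtimes\overline\Gamma$ that identifies the two copies of $\Lambda$. It is a Lie group with identity component $E$ and component group $\Gamma/\Gamma_i$. The map $\alpha$ extends to a homomorphism $\mathbf E\to\overline G$ with kernel $V$. The fiber product
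\[
X=\widetilde Y_i\times_{G/G_i}\overline G
\]
is a principal $\mathbf E/V$-bundle over $Y_i$. As $V$ is contractible, $X$ is the quotient by $V$ of a smooth principal $\mathbf E$-bundle $\widetilde Y_{i+1}\to Y_i$. Define $Y_{i+1}=\overline\Gamma\backslash\widetilde Y_{i+1}$. This is a bundle over $Y_i$ with fiber the torus $E/\Lambda$. The composite $D_{i+1}:\widetilde Y_{i+1}\to X\to\overline G$ is an equivariant submersion, and hence a bundle. Its fibers are $V$-bundles over those of $D_i$, so they are contractible. We take $Y(G,\Gamma)=Y_r$. Its dimension is the sum of the ranks of the groups $\Gamma_i/\Gamma_{i+1}$.

Now let $B=Z\times Q$ be a box in $W\times Y_i$. Its projection to $Y_i$ lifts to $\widetilde Y_i$, and on this lift $D_i$ is a function $d(z)$ of $z$ alone. Lift $d$ to a map $\widetilde d:Z\to\overline G$. This defines a section of $X$ over $B$, which lifts to a section $s$ of $\widetilde Y_{i+1}$. The map $(b,e)\mapsto e\cdot s(b)$ identifies $B\times E/\Lambda$ with the part of $W\times Y_{i+1}$ over $B$, and
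\[
D_{i+1}(e\cdot s(z,x))=\alpha(e)\,\widetilde d(z).
\]
So the sets $\{z\}\times Q\times(e+V)$ lie in leaves. They have the dimension of the leaves and are therefore open in them.
\end{proof}

\subsection{Extension of local solutions}\label{extsection}

Throughout this subsection, $f:M'\to M$ is a leafwise homotopy equivalence of closed foliated manifolds with leaves of dimension $p\geq5$. We fix an inverse $g$, a leafwise homotopy $H$ from $\id_M$ to $fg$, and a leafwise homotopy $H'$ from $\id_{M'}$ to $gf$. The \textbf{tracks of $f$} are the paths $t\mapsto H_t(y)$ and $t\mapsto fH'_t(y')$ in $M$. We assume that an open subset of $M$ is the top $M_r$ of a linear tower, with projections $\pi_i:M_r\to M_i$. These projections are proper.

\begin{definition}
A \textbf{solution} on an open set $U\subset M$ is a foliated local homeomorphism $h:U\to M'$ together with a leafwise homotopy from the inclusion of $U$ to $fh$. A solution \textbf{over} a compact set $A\subset M_i$ is a germ of solutions along $\pi_i^{-1}(A)$.
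\end{definition}

Solutions form a sheaf. Thus solutions over two compact sets that agree over the intersection can be glued.

Let $B=Z\times Q$ be a box in $M_i$. If a leafwise path in $M$ projects into $B$, its \textbf{size} is the diameter of its projection to $Q$. Otherwise its size is infinite. A solution over $A\subset B$ is \textbf{$\delta$-small} if all of its tracks that start in $\pi_i^{-1}(A)$ have size less than $\delta$. We say that $f$ is \textbf{$\delta$-small in $B$} if every track of $f$ that meets $\pi_i^{-1}(Z\times Q_\delta)$ has size less than $\delta$. Both conditions become weaker as $\delta$ increases. For $A\subset B$, the set $A^{+\eta}$ is obtained by taking the $\eta$-neighborhood in each slice.

\begin{proposition}\label{extension}
Let $0\leq i\leq r$, $0<\eta<\frac12$ and $\varepsilon>0$. There is $\delta>0$, depending only on $i,\eta,\varepsilon$ and the dimensions of the manifolds and leaves in the tower, with the following property.

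Let $B=Z\times Q$ be a box in $M_i$ in which $f$ is $\delta$-small, and let $A,C\subset Z\times Q_{2\eta}$ be compact. For every $\delta$-small solution over $A^{+\eta}$, there is an $\varepsilon$-small solution over $A\cup C$ that agrees with it over $A$.
\end{proposition}

We use descending induction on $i$. It is essential that $\delta$ does not depend on the box.

\begin{proof}[Proof for $i=r$]
Let $q=\dim Z$, and let $h$ be the map of the given solution. The construction has $q+1$ stages. Each stage applies Theorem \ref{EKthm} to sets from a finite list that depends only on $\eta$ and the dimensions. Working backwards, we can therefore choose
\[
\min\{\varepsilon/2,\eta/100\}=\varepsilon_q\geq\varepsilon_{q-1}\geq\dots\geq\varepsilon_0\geq\varepsilon'\geq\delta>0
\]
in this order, each so small compared with the preceding ones that the estimates below hold.

\emph{Step 1: approximations near one slice.} By Lemma \ref{transverse}, the set $X_z=f^{-1}(\{z\}\times Q)$ is a $p$-manifold, open in a union of leaves of $M'$, and $f$ restricts to a proper map $f_z:X_z\to Q$. We claim that each $z_0\in Z$ has a neighborhood $N$ with a continuous family of embeddings $\varphi_z:Q_{\eta/4}\to X_z$, $z\in N$, such that
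\begin{equation}\label{phi}
|f_z\varphi_z-\id|<\varepsilon',\qquad f_z^{-1}(Q_{\eta/2})\subset\varphi_z(\operatorname{int}Q_{\eta/4}).
\end{equation}

Since $f$ is $\delta$-small in $B$, the maps $g,H,H'$ show that $f_{z_0}$ is a $\delta$-equivalence over $Q_{\eta/8}$. Theorem \ref{CFthm} gives a map $f'$ within $\varepsilon'$ of $f_{z_0}$ that is a homeomorphism over $Q_{\eta/4}$. Its inverse $\varphi_{z_0}$ satisfies \eqref{phi}.

The image of $\varphi_{z_0}$ is a compact subset of a leaf. This leaf is contractible by Lemma \ref{transverse}, so the image has a neighborhood in $M'$ that is foliated as a product. By the same lemma, we may use $z$ as the transverse coordinate on this neighborhood. Transporting $\varphi_{z_0}$ in the product defines $\varphi_z$. The first condition in \eqref{phi} persists for $z$ near $z_0$ by continuity. So does the second, because $f$ is a closed map and the union of the sets $\varphi_z(\operatorname{int}Q_{\eta/4})$ is open in $M'$.

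\emph{Step 2: a triangulation of the transversal.} Divide $\R^p$ into closed cubes of side $\eta/8$. Let $P$ be the union of those that meet $Q_{2\eta}$, so that $P^{+\eta/2}\subset Q_\eta$. Choose a compact triangulated neighborhood $Z_1\subset Z$ of the projection of $A\cup C$. For a simplex $\sigma$ of $Z_1$, let $L_\sigma\subset P$ be the union of the cubes that contain a point $x$ such that $(z,x)\in A$ for some $z$ in the closed star of $\sigma$. If $\tau$ is a face of $\sigma$, then $L_\tau\supset L_\sigma$.

Take the triangulation so fine that each simplex lies in one of the neighborhoods $N$ of Step 1, and that the given solution is defined on $\sigma\times L_\sigma^{+\eta/2}$ with tracks of size less than $\delta$. The latter is possible because, as the mesh tends to zero, these sets lie in any prescribed neighborhood of $A^{+\eta}$. Fix a family $\varphi_z$ for each $\sigma$, and write $h_z=h(z,\cdot)$. By \eqref{phi}, the maps
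\[
u_z=\varphi_z^{-1}h_z:L_\sigma^{+\eta/2}\to\R^p,\qquad z\in\sigma,
\]
are defined, locally injective, and within $\delta+\varepsilon'$ of the identity. By Lemma \ref{injective}, they are embeddings on $L_\sigma^{+\eta/4}$. Theorem \ref{EKthm}(a) gives a continuous family of homeomorphisms $\Psi_z$ of $\R^p$, $z\in\sigma$, with $\Psi_z=u_z$ on $L_\sigma^{+\eta/8}$. They are as close to the identity as we wish if $\varepsilon'$ is small.

\emph{Step 3: induction over skeleta.} Put $t_k=2^{-k}\eta/8$. For $z$ in the $k$-skeleton of $Z_1$ we construct a continuous family of embeddings $h'_z:P^{+t_k}\to X_z$ such that
\begin{equation}\label{skeleton}
|f_zh'_z-\id|<\varepsilon_k,\qquad h'_z=h_z\ \text{ on }L_\sigma^{+t_k}\quad\text{if }z\in\sigma,\ \dim\sigma\leq k.
\end{equation}
At a vertex, set $h'_z=\varphi_z\Psi_z$.

Let $\sigma$ have dimension $k\geq1$, with its families $\varphi_z$ and $\Psi_z$. For $z\in\partial\sigma$, the embedding
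\[
w_z=\Psi_z^{-1}\varphi_z^{-1}h'_z:P^{+t_{k-1}}\to\R^p
\]
is defined, by \eqref{phi}, and is close to the identity. It equals the identity on $L_\sigma^{+t_{k-1}}$, because $z$ lies in a proper face $\tau$ and $L_\tau\supset L_\sigma$. By Theorem \ref{EKthm}(b), the restrictions of the $w_z$ to $P^{+t_k}$ can be deformed to the identity through embeddings that are close to the identity and fix $L_\sigma^{+t_k}$. The deformation is continuous in $z$. Since $\sigma$ is the cone on $\partial\sigma$, this extends the family $w_z$ over $\sigma$. The formula $h'_z=\varphi_z\Psi_zw_z$ now extends $h'$ over $\sigma$, and \eqref{skeleton} holds.

We end with an injective foliated map $h':Z_1\times P^{+t_q}\to M'$. By invariance of domain, it is an open embedding on the interior, which contains $A\cup C$. It equals $h$ near $A$. Indeed, if $(z,x)\in A$, then each point near $z$ lies in a simplex $\sigma$ containing $z$, and $x\in L_\sigma$.

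It remains to define the tracks. Join $y$ to $fh'(y)$ by the straight segment in its slice. Let $\chi$ be a cutoff function equal to $1$ near $A$ and supported where $h'=h$ and the old tracks have size less than $\delta$. Take the convex combination of the old track, with weight $\chi(y)$, and this segment. The resulting tracks agree with the old ones near $A$, and they have size less than $2\varepsilon_q\leq\varepsilon$.
\end{proof}

\begin{proof}[Proof of the step from $i+1$ to $i$]
Let $m$ and $V\subset\R^m$ be the data of $M_{i+1}\to M_i$. Put
\[
n=17^m,\qquad\theta=\frac{\min\{\eta,1/8\}}{n+2},\qquad\delta_n=\min\{\varepsilon,1/4\}.
\]
For $k=n,\dots,1$, let $\delta_{k-1}\leq\delta_k$ be a number given by the proposition at level $i+1$ for the pair $(\theta,\delta_k)$. We show that $\delta=\delta_0$ works at level $i$.

\emph{Step 1: the choice of scale.} Let $B$, $A$, $C$ and a solution $s_0$ over $A^{+\eta}$ be as in the statement. Identify the part of $M_{i+1}$ over $B$ with $B\times T^m$. Choose a relatively compact open ball $Z_0\subset Z$ that contains the projection of $A\cup C$. Choose a complement $V'$ of $V$ in $\R^m$, and give both $V$ and $V'$ a maximum norm.

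Consider the tracks of $f$ that meet $\pi_i^{-1}(\overline{Z}_0\times Q_\delta)$ and the tracks of $s_0$ that start over $A^{+\eta}$. They form a compact family of paths over $B$. Their projections to $T^m$ lift to paths in cosets of $V$, and the diameters of these lifts are less than some constant $c>0$. Put $S=c/\delta$, and define a norm on $\R^m$ by
\[
\|v+v'\|=\max\{|v|/S,\ |v'|/\rho\},\qquad v\in V,\ v'\in V'.
\]
Since $V\cap\Z^m=0$, we can take $\rho>0$ so small that every nonzero vector of $\Z^m$ has norm at least $2$. Give $T^m$ the quotient metric. Its open balls of radius $1$ are then embedded.

For a leafwise path over $B$, define the \emph{full size} to be the larger of its size in $B$ and the $\|\cdot\|$-diameter of the lift of its projection to $T^m$. All the tracks just considered have full size less than $\delta$. For $K\subset B\times T^m$, let $K^{+\tau}$ be the set obtained by moving the points of $K$ by at most $\tau$ in $Q$ and by vectors of $V$ of norm at most $\tau$.

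\emph{Step 2: a long thin cover.} Choose a maximal set of points $t_a\in T^m$ at mutual distances at least $1/4$. The balls of radius $1/4$ about them cover $T^m$. The open balls of radius $1/8$ are disjoint, so a comparison of volumes shows that at most $17^m=n$ of these points are at distance less than $2$ from a given one, itself included. We can therefore color the points with $n$ colors so that open balls of radius $1$ of the same color are disjoint.

Write $O_a(\tau)$ for the open ball of radius $\tau$ about $t_a$. The set
\[
B_a=Z_0\times Q\times O_a(1)
\]
is a box in $M_{i+1}$. Its transverse coordinates are $(z,v'/\rho)$, and its leafwise coordinates are $(x,v/S)$. The size in $B_a$ of a path that projects into $B_a$ is its full size. By Step 1, $f$ is $\delta$-small in every $B_a$.

\emph{Step 3: induction over colors.} Let $K_0=A\times T^m$. Let $K_k$ be the union of $K_{k-1}$ and the sets $C\times\overline{O_a(1/4)}$ for which $t_a$ has color $k$. Then $K_n=(A\cup C)\times T^m$. We construct solutions $s_k$ over $K_k^{+(n-k)\theta}$ that have tracks of full size less than $\delta_k$ and agree with $s_0$ over $K_0$. The given solution serves for $k=0$, since $n\theta\leq\eta$.

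Suppose that $s_{k-1}$ is given, and put $\tau=(n-k)\theta$. For each $t_a$ of color $k$, let
\[
A_a=K_{k-1}^{+\tau}\cap\bigl(B\times\overline{O_a(1/2)}\bigr),\qquad
C_a=\bigl(C\times\overline{O_a(1/4)}\bigr)^{+\tau}.
\]
These are compact subsets of $B_a$. By the choice of $\theta$, their leafwise coordinates have norm at most $1-2\theta$. The solution $s_{k-1}$ is defined over $A_a^{+\theta}$. Its tracks starting there stay over $B_a$, since $\frac12+\theta+\delta_{k-1}<1$, so it is $\delta_{k-1}$-small in this box. The proposition at level $i+1$ gives a $\delta_k$-small solution over $A_a\cup C_a$ that agrees with $s_{k-1}$ over $A_a$.

Since $\tau\leq1/8$, we have $C_a\cap K_{k-1}^{+\tau}\subset A_a$. Also, the boxes of color $k$ are disjoint. The new solutions therefore glue with $s_{k-1}$ to give $s_k$ over
\[
K_{k-1}^{+\tau}\cup\bigcup_aC_a=K_k^{+\tau}.
\]
Finally, $s_n$ is a solution over $A\cup C$ whose tracks have size less than $\varepsilon$ in $B$.
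\end{proof}

\subsection{Rigidity of foliated homotopy equivalences}

\begin{proposition}\label{towerrigid}
Let $M$ be locally a linear tower over $W$, with leaves of dimension at least five. Let $f:M'\to M$ be a leafwise homotopy equivalence from a closed foliated manifold. Suppose that $f$ is a foliated homeomorphism over a neighborhood of a closed set $A\subset W$, which may be empty. Then $f$ is leafwise homotopic to a foliated homeomorphism by a homotopy that is stationary over $A$.
\end{proposition}

\begin{proof}
The map $f^{-1}$, with constant tracks, is a solution over $A$. Cover $W$ by finitely many compact sets $C_j$, each having a compact neighborhood $C_j'$ in a Euclidean open set $Z_j$ over which $M$ is a linear tower. At level $0$, the set $Z_j$ is a box whose slices are points. All leafwise paths over $Z_j$ have size zero, so the smallness assumptions of Proposition \ref{extension} hold automatically. Apply that proposition to $A\cap C_1'$ and $C_1$, and glue the result to the given solution. This extends the solution over $A\cup C_1$. Continuing in this way, we get a solution $h:M\to M'$ defined everywhere.

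The map $h$ is a local homeomorphism of closed manifolds, and hence a covering. It is a homotopy equivalence because $fh\simeq\id$, so it is a homeomorphism. It maps each leaf onto an open subset of a leaf, and since leaves are connected it maps leaves onto leaves. Composing the homotopy from $\id$ to $fh$ with $h^{-1}$ gives a leafwise homotopy from $h^{-1}$ to $f$, which is stationary over $A$.
\end{proof}

\begin{lemma}\label{polycyclic}
Let $N$ be a closed manifold with a Lie $G$-foliation whose leaves are dense, contractible and of dimension at least five. If $G$ is solvable, then the holonomy group $\Gamma$ is polycyclic, and there is a foliated homeomorphism from $N$ to $Y(G,\Gamma)$.
\end{lemma}

\begin{proof}
The group $G$ and the fibers of $D:\widetilde N\to G$ are contractible. So $N$ is aspherical, and $\Gamma\cong\pi_1N$ is a solvable Poincar\'e duality group. Such groups are polycyclic by a theorem of Bieri \cite{Bi}. Lemma \ref{classifying} gives a leafwise homotopy equivalence $N\to Y(G,\Gamma)$. Its target is a linear tower over a point by Proposition \ref{model}, so Proposition \ref{towerrigid} applies.
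\end{proof}

\begin{theorem}\label{main}
Let $\F$ be a transversely parallelizable foliation of a closed manifold $M$. Suppose that its structural Lie algebra is solvable and that its leaves are contractible and of dimension at least five. Let $(M',\F')$ be any closed foliated manifold.
\begin{enumerate}
\item Every leafwise homotopy equivalence $M'\to M$ is leafwise homotopic to a foliated homeomorphism.
\item Let $f_s:M'\to M$, $s\in D^k$, be a continuous family of leafwise homotopy equivalences such that each map $s\mapsto f_s(y)$ takes values in a single leaf. If $f_s$ is a foliated homeomorphism for $s\in\partial D^k$, then the family can be deformed along the leaves, relative to $\partial D^k$, to a family of foliated homeomorphisms.
\end{enumerate}
In particular, the homeomorphism in (1) is unique up to leafwise isotopy.
\end{theorem}

\begin{proof}
By Theorem \ref{molino} and Lemma \ref{polycyclic}, over each small ball $Z\subset W$ the foliation is homeomorphic to $Z\times Y(G,\Gamma)$, where $G$ is the simply connected group of the structural algebra. By Proposition \ref{model}, $M$ is locally a linear tower. Proposition \ref{towerrigid} now gives (1).

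For (2), let $k\geq1$. Reparametrize so that $f_s$ is a homeomorphism for $s$ near $\partial D^k$, and double the family to a family over $S^k$. We get a map $M'\times S^k\to M\times S^k$, where $S^k$ is foliated by points. Since $D^k$ is contractible, this map is leafwise homotopic to $f_0\times\id$, so it is a leafwise homotopy equivalence. Its target is locally a linear tower over $W\times S^k$. Apply Proposition \ref{towerrigid} with $A=W\times\partial D^k$. Leafwise homotopies preserve the coordinate in $S^k$, so restricting to one hemisphere gives the required deformation.
\end{proof}

When the leaves are dense, we can pass from leafwise to foliated homotopy equivalences.

\begin{proposition}\label{minimal}
Let $\F$ be a Lie $G$-foliation with dense contractible leaves of a closed manifold $M$. Every foliated homotopy equivalence $f$ from a closed foliated manifold $(M',\F')$ to $(M,\F)$ is a leafwise homotopy equivalence.
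\end{proposition}

\begin{proof}
Identify both fundamental groups with $\Gamma$ by means of $f$. We begin with two observations.

First, an equivariant foliated map $\widetilde M\to\widetilde M$ induces a continuous map $G\to G$ that commutes with the left action of the dense subgroup $\Gamma$. The induced map is therefore a right translation.

Second, let $X$ be $M$ or $M'$. Suppose that $D_X:\widetilde X\to G$ is equivariant, constant on leaves, and a local homeomorphism on transversals. Choose a metric on $X$, and consider at each $y\in\widetilde X$ the geodesic disc of a fixed small radius normal to the leaf. By compactness, $D_X$ is injective on these discs, and the image of the disc at $y$ contains $D_X(y)U$ for a fixed neighborhood $U$ of $1\in G$. For $b\in U$, send $y$ to the point of its disc that lies over $D_X(y)b$. Composing such maps, we obtain for each path $a_t$ in $G$ with $a_0=1$ a homotopy $\rho_t$ of equivariant foliated maps with
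\begin{equation}\label{shift}
\rho_0=\id,\qquad D_X\rho_t=D_X\cdot a_t .
\end{equation}

Now let $g$ be a foliated homotopy inverse of $f$, and choose equivariant lifts $\widetilde f$ and $\widetilde g$. By the first observation, $D\widetilde f\widetilde g=D\cdot a$ for some $a\in G$. Precomposing $g$ with a map from \eqref{shift}, we may assume that $a=1$. Then $fg$ is leafwise homotopic to the identity, by Lemma \ref{classifying}.

The map $g$ is locally injective on transversals. It is surjective, being a homotopy equivalence of closed manifolds. If $\F'$ had larger codimension than $\F$, the image of $g$ would be nowhere dense. So the codimensions are equal, and $g$ is a local homeomorphism on transversals. Since $g$ is onto, the map $D'=D\widetilde f$ is everywhere a local homeomorphism on transversals.

Let $H'_t$ be a foliated homotopy from $\id_{M'}$ to $gf$, and lift it starting from the identity. By the first observation, $D'\widetilde H'_t\widetilde g=D\cdot a_t$ for a path $a_t$ with $a_0=1$. As $\widetilde g$ is onto and $D'\widetilde g=D$, we get $D'\widetilde H'_t=D'\cdot a_t$. Let $\rho_t$ be given by \eqref{shift} for $M'$ and the path $a_t^{-1}$. Then $D'\rho_t\widetilde H'_t=D'$, so $\rho_tH'_t$ is a leafwise homotopy from the identity to $(\rho_1g)f$. Thus $f$ has both a left and a right inverse up to leafwise homotopy.
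\end{proof}

\begin{corollary}\label{minimalcor}
Let $\F$ be a Lie foliation of a closed manifold, modelled on a solvable group, with dense contractible leaves of dimension at least five. Every foliated homotopy equivalence from a closed foliated manifold to $\F$ is leafwise homotopic to a foliated homeomorphism.
\end{corollary}

\begin{proof}
Combine Proposition \ref{minimal} with Theorem \ref{main}.
\end{proof}

\subsection{Classification of solvable Lie foliations with contractible leaves}

\begin{theorem}\label{classification}
Consider Lie foliations of closed manifolds that are modelled on simply connected solvable groups and have dense contractible leaves of dimension at least five. For two such foliations, with holonomy groups $\Gamma\subset G$ and $\Gamma'\subset G'$, the following are equivalent.
\begin{enumerate}
\item They are foliated homotopy equivalent.
\item They are related by a foliated homeomorphism.
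\item There is an isomorphism $G'\to G$ that maps $\Gamma'$ onto $\Gamma$.
\end{enumerate}
The holonomy groups that occur in $G$ are exactly the dense polycyclic subgroups of Hirsch length at least $\dim G+5$, and the foliation with holonomy group $\Gamma$ is homeomorphic to $Y(G,\Gamma)$.
\end{theorem}

\begin{proof}
Corollary \ref{minimalcor} shows that (1) implies (2), and the converse is clear. By Lemma \ref{classifying}, (3) implies (1).

Let $f$ be a foliated homeomorphism. It induces an isomorphism $f_*:\Gamma'\to\Gamma$ and a homeomorphism $\overline f:G'\to G$ with $\overline f(\gamma x)=f_*(\gamma)\overline f(x)$. The homeomorphism $x\mapsto\overline f(x)\overline f(1)^{-1}$ agrees with $f_*$ on the dense subgroup $\Gamma'$, so it is an isomorphism of Lie groups. Hence (2) implies (3). The last sentence follows from Proposition \ref{model} and Lemma \ref{polycyclic}.
\end{proof}

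A Lie $G$-foliation is \textbf{homogeneous} if it is induced on a compact quotient $\Gamma\backslash S$ by a surjective homomorphism $S\to G$ of simply connected Lie groups. In the next result the leaves need not be dense.

\begin{corollary}\label{homogeneous}
Let $\F$ be a Lie $G$-foliation of a closed manifold $M$, with solvable structural algebra and contractible leaves of dimension at least five.
\begin{enumerate}
\item Every Lie $G$-foliation of a closed manifold with contractible leaves and the same holonomy group is homeomorphic to $\F$.
\item If $G$ is nilpotent, then $\F$ is homeomorphic to a homogeneous foliation of a nilmanifold.
\item If $G=\R^q$, so that $\F$ is defined by $q$ independent closed one-forms, then $\F$ is homeomorphic to a linear foliation of a torus.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Lemma \ref{classifying} and Theorem \ref{main}.

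If $G$ is nilpotent, the holonomy group $\Gamma$ is finitely generated, torsion-free and nilpotent. By Malcev's theorem it is a lattice in a simply connected nilpotent group $S$, and the inclusion $\Gamma\subset G$ extends to a homomorphism $S\to G$. The image is a connected subgroup of $G$. It is cocompact because $M$ is compact, so it is all of $G$. The resulting foliation of $\Gamma\backslash S$ has holonomy group $\Gamma$, and its leaves are copies of the contractible group $\ker(S\to G)$. Now (2) follows from (1). If $G$ is abelian, so is $S$, which gives (3).
\end{proof}

\begin{remark}\label{sharp}
The homeomorphisms cannot be replaced by diffeomorphisms. Let $\Sigma$ be an exotic sphere of dimension $n\geq7$. The manifold $T^n\#\Sigma$ is the mapping torus of a diffeomorphism of $T^{n-1}$ supported in a disc, so it carries a nonsingular closed one-form. A small perturbation has rationally independent periods and defines a Lie foliation with dense contractible leaves. But $T^n\#\Sigma$ is not diffeomorphic to $T^n$; see \cite[Section 15A]{Wa}.

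The uniqueness in Theorem \ref{main} fails if the leaves are only aspherical. For $n\geq6$, the torus $T^n$, foliated by a single leaf, has homeomorphisms that are homotopic but not isotopic to the identity \cite{Hat}. In our proof, the corresponding hypothesis is the condition $V\cap\Z^m=0$, which allows arbitrarily long boxes. The assumption that the leaves have dimension at least five is used only in Theorem \ref{CFthm}.
\end{remark}

\end{document}
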